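\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\lap}{\lessapprox}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\ext}{\mathrm{ext}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[The 2D Euler equations at a corner]{The 2D Euler equations at a corner:\\ non-uniqueness beyond the right angle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that a single corner of angle larger than $\pi/2$ destroys the uniqueness of solutions with bounded vorticity to the unforced 2D Euler equations. The corner may be obtuse, reentrant, or the tip of a slit, and the rest of the boundary plays no role. Consequently, Yudovich's theorem holds in a polygon if and only if no angle exceeds $\pi/2$. The proof has two parts. We first build a bounded vorticity whose flow through the corner reverses infinitely often as $t\to0$. These reversals then drive a chain of echoes, which carries a free parameter from infinitely small scales to finite ones.
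\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper deals with the uniqueness of solutions to the Euler equations in an open set $\Omega\subset\R^2$,
\begin{equation}\label{Euler}
\pa_tu+u\cdot\nabla u+\nabla p=0,\qquad \operatorname{div}u=0,\qquad u|_{t=0}=u^0,\qquad u\cdot n|_{\pa\Omega}=0 .
\end{equation}
If $\Omega$ is smooth and the vorticity $\omega=\pa_1u_2-\pa_2u_1$ is initially bounded, there is exactly one solution with bounded vorticity, by the theorem of Yudovich \cite{Yud}. G\'erard-Varet and Lacave \cite{GVL} proved that the existence half of this statement needs no regularity of the boundary. They left uniqueness open, and pointed to corners as the first obstacle.

\medskip
Uniqueness was then obtained in domains whose corners have angles at most $\pi/2$ \cite{BDT,LMW,DT}, and in a class of domains without corners that includes the $C^{1,\alpha}$ ones, $\alpha>1/2$ \cite{AN2}. At a wider corner the velocity is not log-Lipschitz. The results that allow such corners restrict the data: the vorticity is constant near the singular part of the boundary \cite{Lac,LZ,HZ}, or it has one sign and lies on one side of the bisector \cite{AN1}. The case of general bounded vorticity is stated as an open question in \cite{LZ,AN1,AN2}. On the negative side, particles can reach a reentrant corner in finite time \cite{KZ,LZ}. Non-uniqueness is known in the plane for \emph{unbounded} vorticity, with a force \cite{Vis} and, in recent preprints, without one \cite{Choi,Coi,HQSZ}.

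{\em Our aim is to show that the right angle is the exact threshold: one wider corner is enough for non-uniqueness, with bounded vorticity and with no force.}

\medskip
We identify $\R^2$ with $\C$, denote the position by $Z$, and assume the following.
\begin{description}
\item[(H1) (domain)] $\Omega$ is connected and of one of the two types treated in \cite{GVL}. It is either a bounded simply connected domain from which finitely many (possibly no) disjoint connected compact sets of positive capacity are removed, or the exterior of one such compact set.
\item[(H2) (corner)] Near the origin, $\Omega$ coincides with the sector $\{0<\arg Z<\theta\}$, where $\pi/2<\theta\le2\pi$ and $\theta\ne\pi$.
\end{description}
A \emph{Yudovich solution} is a field $u\in L^\infty_{\rm loc}(\R^+;L^2_{\rm loc}(\overline\Omega))$ with $\omega\in L^\infty(\R^+;L^1\cap L^\infty(\Omega))$ which solves \eqref{Euler} in the sense of \cite{GVL}. That is, $u(t)$ is orthogonal to all square integrable gradients with bounded support, and
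\begin{equation}\label{weak}
\int_0^\infty\!\!\int_\Omega\big(u\cdot\pa_t\Phi+(u\otimes u):\nabla\Phi\big)=-\int_\Omega u^0\cdot\Phi(0,\cdot)
\end{equation}
for all divergence free $\Phi\in C_c^\infty([0,\infty)\times\Omega)$.

\begin{theorem}\label{thm1}
Assume (H1)-(H2). There is an initial velocity $u^0$, with bounded vorticity supported in any prescribed neighborhood of the corner, which gives rise to a family $(u^\varphi)_{\varphi\in\R/2\pi\mathbb Z}$ of global Yudovich solutions. No two of them agree on a time interval $(0,t)$.
\end{theorem}

This applies to every obtuse triangle, to an L-shaped room, and to the flow around a square or a flat plate. It also applies to a convex domain whose boundary is analytic except at one obtuse corner with straight sides. Together with \cite[Theorem 1.1]{LMW}, which gives uniqueness when all angles are at most $\pi/2$, it settles the case of polygons.

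\begin{theorem}\label{thm2}
Let $\Omega$ be a bounded simply connected polygon. Yudovich solutions of \eqref{Euler} are unique for all initial data with bounded vorticity if and only if all angles of $\Omega$ are at most $\pi/2$.
\end{theorem}

Let us describe the proof. Fluid that turns an obtuse corner close to the wall is strongly sheared. A reentrant corner is divided by the streamlines of a suitable potential flow into two or three obtuse sectors, in which the same happens. In Section \ref{sec2} we place near the corner a sequence of oscillating \emph{packets} of vorticity. Suppose that packet $j+1$ has imprinted a small wave on packet $j$. After one passage through the corner the shear unmixes this wave, and packet $j$ imprints it on the larger packet $j-1$. If the flow reverses at times $t_j\to0$, the wave can arrive from $j=\infty$ with any phase $\varphi$.

The main difficulty is to produce these reversals without a force. The flux through the corner must vanish to infinite order at $t=0$ without being zero, whereas smooth vorticity supported away from the boundary gives a flux which is analytic in time. In Section \ref{sec3} we construct small vortices with bounded vorticity and arbitrarily fast internal dynamics, whose far field is a prescribed function of time. An iteration on shrinking domains of complex times then yields the required flux. Section \ref{sec4} combines the two constructions.

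\medskip
Several ideas are borrowed. The unmixing is the Orr mechanism, and its nonlinear use is the echo of plasma physics \cite{GOM}; see \cite{BM,DZ} for chains of echoes in fluids. Non-uniqueness through a cascade from infinitely small scales appears in \cite{CP,Choi}. The time-of-flight coordinate $\tau$ below is close to the change of variable of \cite{AN2}. Our fast vortices are truncations of the flow of Bahouri and Chemin \cite{BC}. The Lagrangian equations are treated as a holomorphic ODE, following Serfati \cite{Ser} and Shnirelman \cite{Shn}. Two standard facts on Cauchy integrals are recalled in Appendix \ref{app}.

\section{The vorticity near the corner}\label{sec2}

\subsection{Charts and Biot-Savart law}\label{charts}
Let $q\in\{1,2,3\}$ be the largest integer strictly smaller than $2\theta/\pi$, and set
\[
a=\frac{2\theta}{q\pi}-1,\qquad b=\frac{2\theta}\pi-1=qa+q-1,\qquad b_0=\lfloor b\rfloor .
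\]
Then $0<a<1$ and $qa\le1$. In particular $q=1$ if $a>1/2$. Let $z={\rm const}\cdot Z^{\pi/\theta}$, which ranges in a half-disk, and $\zeta=x+iy=z^q$. We fix the constant so that the area element is $|\zeta|^{a-1}dx\,dy$. We describe a velocity by any of the three \emph{fields} $\cW$, $U$, $W$ given by $(u_1-iu_2)\,dZ=\cW\,dZ=U\,dz=W\,d\zeta$. Particles move according to
\begin{equation}\label{motion}
\dot Z=\overline\cW,\qquad \dot z=q^{-2}|z|^{1-b}\,\overline U,\qquad \dot\zeta=|\zeta|^{1-a}\,\overline W .
\end{equation}
The \emph{speed} of a field will always mean $|\zeta|^{1-a}|W|=q^{-1}|z|^{1-qa}|U|$.

Our flows have zero circulation around the obstacles. By the Hodge decomposition of \cite{GVL}, the stream function is then the integral of $\omega$ against the Dirichlet Green function plus finitely many products of harmonic functions, which are constant on the sides of the corner. Let $\mu$ be the part of the measure $\omega\,dZ$ that lies in a small fixed half-disk around $z=0$. In that half-disk, Schwarz reflection gives
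\begin{equation}\label{BS}
U=U_\mu+U_\ext,\qquad U_\mu(z)=\frac1{2\pi i}\int\Big(\frac1{z-z'}-\frac1{z-\bar z'}\Big)d\mu(z').
\end{equation}
Here $U_\ext$ is the integral of the whole vorticity against a kernel which is holomorphic in $z$, real for real $z$, and harmonic in the source, also across the real axis of the half-disk. In the variable $\zeta$ we have $W_\mu=\int K(\zeta,\zeta')\,d\mu$, with
\begin{equation}\label{kernel}
|K|\lesssim\Big(1+\Big|\frac{\zeta'}\zeta\Big|^{1-1/q}\Big)\Big(\frac1{|\zeta-\zeta'|}+\frac1{|\zeta-\bar\zeta'|}\Big).
\end{equation}

Let $H_l(Z')$ be the $l$-th Taylor coefficient at $z=0$ of the field $U$ of a unit point vortex at $Z'$. It is harmonic in $\Omega$, and equals $-\pi^{-1}\Im z'^{-l-1}+O(1)$ near the corner. A harmonic function with $\pa_1^2H=0$ is a polynomial. So the functions $\pa_1^2H_l$ are linearly independent on any open set, and we can fix points $Z_0,\dots,Z_{b_0}$, as close to the corner as we wish, such that
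\begin{equation}\label{sites}
\det\big(\pa_1^2H_l(Z_g)\big)_{0\le l,g\le b_0}\neq0 .
\end{equation}
All the vorticity will lie in small disjoint disks around the $Z_g$, and in a half-disk as above, taken far from these disks.

\subsection{Scales and labels}
Let $\beta>0$ be small, depending only on $\theta$, and $\delta=\beta^2$. Set
\begin{gather*}
L_j=(1+\delta)^j,\qquad t_j=L_j^{-1/2},\qquad I_j=[t_{j+1},t_j],\qquad \sigma_j=(-1)^j,\\
s_j=e^{-L_j},\qquad N_j=e^{\beta L_j},\qquad G_j=e^{\delta L_j}=N_j^\beta,\qquad r_j=s_jN_j^{-a/(1-a)}.
\end{gather*}
Packets will have indices $j\ge j_0$, with $j_0$ large. We write $X\lap Y$ if $X\le G_j^CY$, where $j$ is the index under discussion and \emph{$C$ depends only on $\theta$}, and $X\approx Y$ if $X\lap Y\lap X$. Such a factor absorbs constants and powers of $L_j$. For $\beta$ small it is less than any given positive power of $N_j$. Note that $r_{j\pm1}\approx r_j$, and that $N_i\approx N_j$ when $r_i/r_j$ lies between two fixed powers of $N_j$. We often drop the index of $N$.

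The flow that we want near the corner is $W\simeq\dot s_*(t)$, where
\begin{equation}\label{signal}
s_*(t)=e^{-1/t^2}\sin\Big(\frac{\pi\log t^{-2}}{\log(1+\delta)}\Big).
\end{equation}
On $I_j$, this function has the sign $\sigma_j$, and $|s_*|\le s_j$.

In the first sector $0<\arg z<\pi/q$, where $y>0$, and for $s\in\R$, we define the \emph{labels}
\[
p^\pm=\kappa y^a\pm(\tau-s),\qquad \tau=\int_0^x|v+iy|^{a-1}dv,\qquad \kappa=\int_0^\infty\big(v^{a-1}-|v+i|^{a-1}\big)dv>0 .
\]
They are coordinates, and $dp^+dp^-$ is $2\kappa ay^{a-1}$ times the area element. If $s=s(t)$ and $V=W-\dot s$, then \eqref{motion} becomes
\begin{equation}\label{labels}
\dot p^\pm=\pm\Re V-E^\pm\Im V,\qquad E^\pm=|\zeta|^{1-a}\pa_yp^\pm,\qquad E^++E^-=2\kappa a(|\zeta|/y)^{1-a}.
\end{equation}
Let $\sigma$ be the sign of $s$, and $x_0=\sigma|as|^{1/a}$ the point with labels $(0,0)$. We call $p^\sigma$ the \emph{active} label and $p^{-\sigma}$ the \emph{passive} one. Where $\sigma x>0$,
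\begin{equation}\label{active}
p^\sigma=\frac{|x|^a}a-|s|+\int_{|x|}^\infty\big(v^{a-1}-|v+iy|^{a-1}\big)dv=\frac{|x|^a}a-|s|+O(y^2|x|^{a-2}),\qquad |E^\sigma|\lesssim1 .
\end{equation}
Thus the active label gives the position along the ray. The two labels exchange their roles at each passage through the corner.

Packet $j$ will live in the box
\[
\cQ_j=\big\{|p^{\sigma_i}-r_i|\le10\,r_i/G_i\ \text{ for } i=j,\,j+1\big\}.
\]
Define $y_j$ by $2\kappa y_j^a=r_j+r_{j+1}$, and put $z_j=y_j^{1/q}$ and $A_j=(1+|s|/r_j)^{(1-a)/a}$. On $\cQ_j$ we have $y=y_j(1+O(G_j^{-1}))$ and, for $m\ge1$,
\begin{equation}\label{geom}
|\zeta|^{1-a}\asymp\frac{A_jy_j}{r_j},\qquad|\zeta-x_0|\lesssim A_jy_j,\qquad|\pa_p^m\zeta|\lesssim\frac{A_jy_j}{r_j^m},\qquad\Big|\frac{\pa\zeta}{\pa p^{-\sigma}}\Big|\lesssim\frac{y_j}{r_j}.
\end{equation}
These bounds follow by scaling if $|s|\lesssim r_j$, and from \eqref{active} otherwise. Let $[V]_j$ be the maximal speed of $V$ on $\cQ_j$, divided by $y_j$. By \eqref{labels}, a particle in $\cQ_j$ satisfies
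\begin{equation}\label{rates}
|\dot p^{-\sigma}|\lesssim r_j[V]_j,\qquad|\dot p^\sigma|\lesssim r_j[V]_j/A_j .
\end{equation}

When $\sigma=\sigma_j$, the boxes $\cQ_{j-1}$ and $\cQ_j$ have the same range of active labels, and we call them \emph{aligned}. Any other two boxes $\cQ_i$, $\cQ_j$ with $i<j$ are at distance $\gtrapprox A_iy_i\gtrsim A_jy_j$ in the $\zeta$ plane, and so are $\cQ_i$ and $x_0$. Indeed, their heights differ by about $y_i$, which is enough if $|s|\lesssim r_i$. Otherwise we use \eqref{active} and the fact that their active labels differ by at least $r_{i+1}/2$.

\subsection{The packets}
Let $\Lambda_j(s)=\ell_j|as|^{(1-a)/a}$, where $\ell_j$ is chosen so that $\Lambda_j(s_*(t))=y_{j-1}$ when $t^{-2}=L_j+1$. Then $\ell_j\approx r_j/N_j$. Let $\iota_j=1$ if $q=1$ or $\sigma_j=1$, that is, if the packets run along a wall during $I_j$. Let $\iota_j=0$ otherwise. We set $\vartheta_j=(y_j/y_{j-1})^{\iota_j}$ and
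\begin{equation}\label{Bj}
\Theta_j(\Lambda)=\tfrac12\big(e^{-(y_{j-1}-y_j)/\Lambda}-\iota_je^{-(y_{j-1}+y_j)/\Lambda}\big),\qquad \frac1{B_j}=\int_{I_j}\Theta_j\big(\Lambda_j(s_*(t))\big)\,dt .
\end{equation}
For $L_j+1\le t^{-2}\le L_j+2$ the integrand is comparable to $\vartheta_j$. Hence $1\le B_j\lesssim L_j^2/\vartheta_j$.

Introduce the phases $\xi_j=(p^{\sigma_j}-r_j)/\ell_j$ and the numbers $n_j=r_j/(G_j\ell_j)\approx N_j$. Fix $\chi\in C_c^\infty(-1,1)$, nonnegative and equal to $1$ on $[-\frac12,\frac12]$. Let $c_*=J_1(1)\int\chi>0$, where $J_1$ is the Bessel function. At $t=0$, where $s=0$, \emph{packet $j$} is the vorticity measure $f_j\,dp^+dp^-$, with
\[
f_j=\sigma_{j+1}\alpha_j\,\chi\Big(\frac{\xi_j}{4n_j}\Big)\chi\Big(\frac{\xi_{j+1}}{n_{j+1}}\Big)\cos(\xi_j-\xi_{j+1}),\qquad
\alpha_j=\frac{B_j\,\ell_{j-1}\,y_{j-1}^{1-a}}{2\kappa a\,c_*\,n_{j+1}\ell_{j+1}} .
\]
Its vorticity has size $\approx N_j^{-1}$. As a function of $z/z_j$, it has $C^{1/2}$ norm at most $N_j^{-1/3}$, and it is supported near the center of one of two fixed small disks $\mathbb D_{\sigma_j}$ of the upper half-plane.

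For $\varphi\in\R/2\pi\mathbb Z$, let $S_j^\varphi$ be the shear $(\xi_j,\xi_{j+1})\mapsto(\xi_j+\sin(\xi_{j+1}-\varphi),\xi_{j+1})$. The mean value of $e^{-iv-i\sin v}$ is $-J_1(1)$. Therefore
\begin{equation}\label{echo}
\int f_j\circ(S_j^\varphi)^{-1}\,dp^{\sigma_{j+1}}=\sigma_jc_*\alpha_jn_{j+1}\ell_{j+1}\Big(\chi\Big(\frac{\xi_j}{4n_j}\Big)\cos(\xi_j-\varphi)+O(N_j^{-1/2})\Big).
\end{equation}
This is the echo: a wave of phase $\varphi$ received in one label reappears in the other.

\subsection{The field of a packet}
\begin{lemma}\label{strip}
If the vorticity of $\mu$ is bounded by $\varpi$ and supported in $\{|y|\le Y\}$, with $Y\le1/2$, then $|W_\mu|\lesssim\varpi Y|\log Y|\,|\zeta|^{a-1}$. If $q=1$, one can replace $|\zeta|$ by $|\zeta|+Y$.
\end{lemma}
\begin{proof}
We use \eqref{kernel} and $1-1/q\le1-a$. The quantity $|\zeta|^{1-a}|K||\zeta'|^{a-1}$ is $\lesssim|\zeta-\zeta'|^{-1}+|\zeta-\bar\zeta'|^{-1}$ if $|\zeta'|\ge|\zeta|/2$, and $\lesssim|\zeta|^{-a}|\zeta'|^{a-1}$ otherwise. We integrate over the strip. If $q=1$ and $|\zeta|\le Y$, a direct integration gives $|W_\mu|\lesssim\varpi Y^a$.
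\end{proof}

Let $\mu_j$ be the image of $f_j\,dp^+dp^-$ under an injective map which moves both labels by at most $e_jr_j$, and the active label by at most $e_j'r_j$. Assume that $e_j\le N_j^{-0.9}$ and that the vorticity of $\mu_j$ is $\lap N_j^{-1}$. Write $W_j=W_{\mu_j}$ and $U_j=U_{\mu_j}$. We measure the cancellations in $\mu_j$ by
\[
m_j=\frac1{r_jy_j}\sup\Big\{\Big|\int H\,d\mu_j\Big|\ :\ |\pa_p^mH|\le r_j^{-m}\text{ on }\cQ_j\text{ for }0\le m\le4\Big\}.
\]

\begin{lemma}\label{packet}
\begin{itemize}
\item[i)] The speed of $W_j$ is everywhere $\lap N^{-1}y_j\min(1,A_je_j'+e_j+N^{-1})$.
\item[ii)] $m_j\lap N^{-1}(e_j+N^{-1})$.
\item[iii)] If $\zeta$ and $\bar\zeta$ are at distance at least $\gamma A_jy_j$ from $\cQ_j$, with $\gamma\le1$, the speed of $W_j$ at $\zeta$ is $\lesssim\gamma^{-5}m_jy_j$. If $q=1$ and $\zeta_1,\zeta_2$ are two such points, then
\[
|W_j(\zeta_1)|\lesssim\gamma^{-5}\frac{m_jr_j}{A_j},\qquad|W_j(\zeta_1)-W_j(\zeta_2)|\lesssim\gamma^{-6}\frac{m_jr_j}{A_j}\frac{|\zeta_1-\zeta_2|}{A_jy_j}.
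\]
\item[iv)] If the packet is transported by $\dot s+V$, and $V-W_j$ is holomorphic on $\cQ_j$, then
\[
m_j(t)\lap N^{-5}+\int_0^t[W_j]_j\big([W_j]_j+[V]_j\big).
\]
\end{itemize}
\end{lemma}
\begin{proof}
i) The bound $N^{-1}y_j$ is Lemma \ref{strip}. Next, we compare $\mu_j$ with the undisplaced packet, at the same value of $s$. By \eqref{geom}, particles are moved in the $\zeta$ plane by $\lesssim y_j(A_je'_j+e_j)$. Lemma \ref{cauchy1}, applied in the variable $z$, gives the stated bound for the difference of the two fields where $|z|$ is comparable to its values on $\cQ_j$. The bound extends to smaller $|z|$ because $qa\le1$, and to larger $|z|$ by the maximum principle for $zU$. It remains to treat the undisplaced packet. A translation by $\pi$ of the passive phase changes $f_j$ into $-f_j$, up to a term of relative size $\lap N^{-1}$. By the previous argument and Lemma \ref{strip}, its speed is $\lap N^{-2}y_j$.

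ii) For the undisplaced packet, four integrations by parts give $m_j\lap N^{-5}$. The displacement changes $H$ by $O(e_j)$, and the total variation of $\mu_j$ is $\lap N^{-1}r_jy_j$.

iii) By \eqref{BS} and \eqref{geom}, the derivatives of order $m$ of $|\zeta|^{1-a}K(\zeta,\cdot)$ with respect to the labels are $\lesssim(\gamma r_j)^{-1-m}$. The other two bounds are obtained in the same way.

iv) We cut off $H$ so that it is supported in $\cQ_j$. Let $v$ and $v_j$ be the physical velocities associated with $V$ and $W_j$. Then $\frac d{dt}\int H\,d\mu_j=\int(\operatorname{curl}v_j)\,v\cdot\nabla H$. For divergence free fields $v,v'$, the vector $(\operatorname{curl}v)v'+(\operatorname{curl}v')v$ is the divergence of a bilinear expression in $(v,v')$. As $v-v_j$ is curl free on $\cQ_j$, the integral is $\lesssim\int|v_j|(|v_j|+|v|)|\nabla^2H|$. Let $h=y_j|\zeta|^{(a-1)/2}$. Then $|\nabla^2H|\lap h^{-2}$, $|v|\lesssim h[V]_j$ and $|v_j|\lesssim h[W_j]_j$, while $\cQ_j$ has area $\lesssim r_jy_j$.
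\end{proof}

\section{Generation of the flux through the corner}\label{sec3}

We now choose the vorticity near the points $Z_g$. This is done in a model system, whose solutions are holomorphic in time because a packet is no longer driven once $s_*$ becomes too large for it.

For $f$ holomorphic in $t$ we write $f^*(t)=\overline{f(\bar t)}$. Positions and their starred versions are treated as independent unknowns, and each equation comes with its starred copy. Complex times will range in the convex sets
\[
\cL(\nu,M)=\{|\Im\nu t|<\tfrac\pi4,\ |\tanh\nu t|<\tanh M\}.
\]
The last condition reads $\cosh(2\nu\Re t)<\cosh(2M)\cos(2\nu\Im t)$. The real points of $\cL(\nu,M)$ are those with $|t|<M/\nu$, and its diameter is $O(M/\nu)$. We shall use that a bounded holomorphic map on a ball of a Banach space is Lipschitz on a smaller ball, and we apply Gronwall's lemma along rays from $t=0$.

\subsection{A vortex with prescribed quadrupole}\label{blocks}
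In this subsection we work in the whole plane. The number $M\ge1$ is fixed, and constants may depend on it. Let $\nu$ be a large integer and $0<h\le e^{-\nu^{3/2}}$.

Let $\mathsf M(v)w=\cosh(v)\,w+\sinh(v)\,\bar w=e^vw_1+ie^{-v}w_2$. This map is invertible for $|\Im v|<\pi/4$. Let $\omega_\times=\frac\pi{2\log2}\operatorname{sgn}(w_1w_2)$ on the annulus $1<|w|<2$. Taking $w_2/w_1$ as the angular variable, one finds that
\begin{equation}\label{strain}
-\frac1{2\pi i}\int\frac{\omega_\times(w)}{(\mathsf M(v)w)^2}\,dw=1\qquad\text{for all such }v .
\end{equation}
Let $\omega_c$ be smooth, even, of mean zero, bounded by $3$, supported in the annulus and close to $\omega_\times$ in $L^1$. Let $\rho_m=\rho^m$ for $1\le m\le\nu$, where $\rho$ is a small constant, and let $\rho_{\nu+1}=h^4$. A \emph{block} is the vorticity
\[
\sum_{m=1}^\nu\omega_c(Z/\rho_m)+f(Z/\rho_{\nu+1}).
\]
It consists of $\nu$ rings and of a \emph{core} $f$. The core is smooth, even, of mean zero, supported in the unit disk, and $\|f\|_{C^1}\le h$.

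Let the block move in its own field, plus a holomorphic external field whose derivative is at most $1$ on a large fixed disk around it. Its center $Z_c$ is the point moved by the rings and by the external field. We write the particles of piece $m$ as $Z_c+\rho_mY_m(t,w)$, and call $(Y_m)\in\ell^\infty(C^{1,1/2})$ the \emph{shape}. Suppose that each $Y_m$ is close to some $\mathsf M(v)$, $v\in\cL(1,M+6)$. We expand the fields of the outer rings at the center, use Lemma \ref{cauchy2} for the piece itself, and bound the inner pieces by their size. For $\rho$ small this gives
\begin{equation}\label{shape}
\dot Y_m^*=\Sigma_mY_m+O(1),\qquad\Sigma_m=-\frac1{2\pi i}\sum_{m'<m}\int\frac{\omega_c}{Y_{m'}^2}\,dw .
\end{equation}
The right-hand side is holomorphic in the shape and $O(\nu)$, so it is $O(\nu)$-Lipschitz. By \eqref{strain}, the distance $e$ from the shape to $(\mathsf M((m-1)t))_m$ satisfies
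\[
|\dot e|\le C\nu\big(e+\|\omega_c-\omega_\times\|_{L^1}\big)+C(\omega_c),
\]
with $C$ independent of $\omega_c$. We choose first $\omega_c$, then $\nu$ large. \emph{The shape then exists on $\cL(\nu,M+6)$, and $e$ is as small as we wish there. An external field with derivative $O(D)$ changes the shape by $O(D)$.}

With no external field, $Z_c=0$ and the $Y_m$ are odd. In that case we denote the quadrupole moment by $Q_f(t)=\int Z^2\omega(t,Z)\,dZ$.

\begin{lemma}\label{quad}
Let $F=F^*$ be holomorphic on $\cL(\nu,M+6)$, with $|F|\le\nu$. If $\nu$ is large, there is a core $f$ such that $|Q_f-Q_0-h^{21}F|\le h^{21.5}$ on $\cL(\nu,M)$.
\end{lemma}
\begin{proof}
Note that $\nu$ and $1/\rho_\nu$ are $h^{-o(1)}$.

\emph{a) Response of the rings.} We use the norm $\|Y\|_\bullet=\max_{m\le\nu}\rho_m^4\|Y_m\|$. By symmetry, ring $m'$ creates a field $O(\rho_{m'}^4|Z|^{-3})$ far outside itself. So the equation of the rings is also $O(\nu)$-Lipschitz in this norm, and so is their quadrupole moment $Q[Y]$. Replace the core by the field $\tilde Q/(2\pi iZ^3)$, with the feedback $\tilde Q=h^{21}F+Q_0-Q[Y]$. This forces the rings by $O(|\tilde Q|)$ in $\|\cdot\|_\bullet$. By Gronwall's lemma the solution exists on $\cL(\nu,M+6)$, and $\tilde Q=O(\nu h^{21})$.

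The moments of order four and higher of a true core force the rings by $O(h^{24})$. By the same estimate, it is enough to find a core whose flow $Y=Y_{\nu+1}$ satisfies
\begin{equation}\label{coregoal}
\mathfrak q:=\int Y^2f\,dw=\tilde{\mathfrak q}+O(h^{5.9})\quad\text{on }\cL(\nu,M),\qquad\text{where }\tilde{\mathfrak q}=h^{-16}\tilde Q=O(\nu h^5).
\end{equation}

\emph{b) Moments of the core.} We shall have $\|f\|_{L^1}\lesssim h^2$ and $\|f\|_{C^1}\le h^{2-o(1)}$. Let $\Sigma$ be $\Sigma_{\nu+1}$ for the block without core. The field of the rings is odd, so $\dot Y^*=\Sigma Y+\mathcal C_f[Y]+O(h^7)$, with $\mathcal C_f$ as in Lemma \ref{cauchy2}. Hence $Y=\mathsf aw+\mathsf b\bar w+O(h^{2-o(1)})$ in $C^1$, where the linear part is the flow of $\Sigma$. It is close to $\mathsf M(\nu t)$, and $\mathsf a\mathsf a^*-\mathsf b\mathsf b^*=1$. Let $\mathfrak i=\int YY^*f$. Symmetrizing the double integrals, we get
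\begin{equation}\label{moments}
\dot{\mathfrak q}=2\Sigma^*\mathfrak i+\mathcal N+O(h^8),\qquad\dot{\mathfrak i}=\Sigma\mathfrak q+\Sigma^*\mathfrak q^*+O(h^8),
\end{equation}
where, since $\int f=0$,
\[
\mathcal N=\frac i{2\pi}\iint f(w)f(w')\frac{Y(w)-Y(w')}{Y^*(w)-Y^*(w')}=\frac i{2\pi\mathsf a^{*2}}\sum_{k\ge1}(-\mathsf v)^{k-1}\mathfrak m_k+O(h^{6-o(1)}).
\]
Here $\mathsf v=\mathsf b^*/\mathsf a^*$, $\mathsf e(w)=w/\bar w$, and $\mathfrak m_k=\iint f(w)f(w')\,\mathsf e(w-w')^k$.

Define $\tilde{\mathfrak i}$ and $\tilde{\mathcal N}$ from $\tilde{\mathfrak q}$ by \eqref{moments} without the errors, with $\tilde{\mathfrak i}(0)=0$. The function $\mathsf v$ is close to $\tanh\nu t$. By Rouch\'e's theorem it can serve as a coordinate in $|\mathsf v|\le\tanh(M+5)$, and $|\mathsf v|\le\tanh(M+1)$ on $\cL(\nu,M)$. So $\tilde{\mathcal N}$ has an expansion of the above form, with coefficients $|\tilde{\mathfrak m}_k|\le h^{5-o(1)}\tanh(M+5)^{-k}$.

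Let $k_1=O(|\log h|)$ be the first integer with $\tanh(M+1)^{k_1}\le h^2$. On $\cL(\nu,M)$, the terms with $k>k_1$ contribute $O(h^6)$ to both series. Moreover $|\log\tanh(M+5)|\le e^{-8}|\log\tanh(M+1)|$, so that $|\tilde{\mathfrak m}_k|\le h^{4.999}$ for $k\le k_1$. Therefore \eqref{coregoal} holds provided that
\begin{equation}\label{corecond}
\mathfrak q(0)=\tilde{\mathfrak q}(0),\qquad\mathfrak i(0)=0,\qquad\mathfrak m_k=\tilde{\mathfrak m}_k+O(h^{5.95})\quad(1\le k\le k_1).
\end{equation}

\emph{c) Choice of the core.} We take $f=h^2f'+h^3f''$. The function $f'$ is radial. It is a bump of mass one and radius $k_1^{-2}$, minus a function bounded in $C^1$ and chosen so that $\int f'=\int|w|^2f'=0$. Then $f'*\mathsf e^k=\mathcal J_k(|w|)\,\mathsf e^k$. The convolution of the second part with $\mathsf e^k$ vanishes at $0$ and is Lipschitz, uniformly in $k$. Hence $|\mathcal J_k-1|\le\frac1{10}$ for $k\le k_1$ on some fixed small annulus $\rho'\le|w|\le2\rho'$. Let $f''=2\Re\sum_{k=1}^{k_1}\chi_k(|w|)\,\mathsf e^{-k}$, where the $\chi_k$ are supported in this annulus and
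\[
2h^5\int\chi_k\mathcal J_k\,dw=\tilde{\mathfrak m}_k,\qquad h^3\int\chi_1|w|^2dw=\tilde{\mathfrak q}(0).
\]
The functions $\mathcal J_1$ and $|w|^2$ are uniformly independent on the annulus, so we can achieve $\|f''\|_{C^1}\le h^{-0.01}$. In $\mathfrak m_k$, the term $f'f'$ vanishes by rotation invariance, the cross term equals $\tilde{\mathfrak m}_k$, and the last term is $O(h^{5.98})$. This gives \eqref{corecond}.
\end{proof}

\subsection{The model system}\label{model}
Let $\psi_j=(1+\delta)|\log r_j|$ and
\[
g^j(t)=\frac{\dot s_*(t)}{2r_j}\operatorname{erfc}\Big(\frac{\psi_j-t^{-2}}{\delta^2\sqrt{\psi_j}}\Big),\qquad\mathbf g=(g^j)_{j\ge j_0}.
\]
Recall that $|\operatorname{erfc}v|\le e^{-\Re v^2}$ for $\Re v\ge0$, and $\operatorname{erfc}(-v)=2-\operatorname{erfc}v$. For small real $t$ this gives
\begin{equation}\label{cut}
|r_jg^j(t)-\dot s_*(t)|\le e^{-1/(\delta t)^2}\qquad\text{if }e^{-(1-3\delta)/t^2}\le r_j .
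\end{equation}
It also gives $\|\mathbf g(t)\|_{\ell^\infty}\le Ce^{-c/|t|^2}$ in a thin sector $\mathcal S=\{|t|\le1,\ |\arg t|\le c'\}$, with constants depending only on $\beta$. Indeed, if $\Re t^{-2}\le(1-\delta/4)\psi_j$, the erfc factor is at most $r_j$. Otherwise it is $O(e^{\delta/(20|t|^2)})$, and $|e^{-1/t^2}|/r_j\le e^{-\delta\Re t^{-2}/2}$.

The blocks come in generations $n\ge n_0$, with parameters
\[
D_n=h_n^{23},\quad R_n=D_n^{100},\quad\eps_n=R_n^4h_n^{21},\quad\eps_{n+1}=\eps_nh_n^{1/4},\quad\nu_n=\big\lceil M_0|\log\eps_n|^{1/2}\big\rceil,
\]
starting from $h_0=1/2$. Thus $\log\eps_{n+1}/\log\eps_n$ is a constant in $(1,2)$, and $\nu_{n+1}/\nu_n$ has a limit larger than $1$. Let $\mathbf g_n$ be the Cauchy integral of $\mathbf g$ over the part of $\pa\mathcal S$ where $e^{-c/|t|^2}\ge\eps_n^3$. We fix $M_0$ so large that the contours of $\mathbf g_n$ and $\mathbf g_{n+1}$ do not meet $\{|\Im t|\le2/\nu_n,\ |t|<1\}$. Then we fix $M\ge2M_0(40/a)^{1/2}$ so large that, for large $n$,
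\[
\cL_{n+1}\subset\cL(\nu_n,M),\qquad\text{where }\cL_n:=\cL(\nu_n,M+6).
\]
For large $n$, the function $\mathbf g_n$ is holomorphic and uniformly bounded on $\cL_n$, and
\begin{equation}\label{gn}
\|\mathbf g_{n+1}-\mathbf g_n\|\le\eps_n^2\ \text{ on }\cL_n,\qquad\|\mathbf g-\mathbf g_n\|\le\eps_n^2\ \text{ on }[0,\tfrac12].
\end{equation}

Fix five unit complex numbers $\mathsf u_i$ such that the map
\begin{equation}\label{five}
(Q_i)\in\R^5\mapsto\Big(\sum Q_i,\ \sum Q_i\mathsf u_i^{-4},\ \sum Q_i\mathsf u_i^{-5}\Big)\in\R\times\C^2
\end{equation}
is invertible. Generation $n$ consists of one block centered at each point $Z_g+D_n\mathsf u_i$ and, at distance $D_n^2$ from it, of a \emph{twin} block without core. These blocks have parameters $(\nu_n,h_n)$ and are dilated by the factor $R_n$. The twin serves to cancel the moment $Q_0$ of Lemma \ref{quad}, so we rotate it by $\pi/2$, which changes the sign of its quadrupole moment.

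\emph{Model $n$} contains all packets $j\ge j_0$ and the generations $n'<n$. The blocks move with the velocity given by the Biot-Savart law, and so do passive points $Z_g(t)$ starting from $Z_g$. Let $TU=\sum_{l\le b_0}c_l(t)z^l$ be the sum of the Taylor polynomials of $U_\ext$ and of all the $U_j$. Packet $j$ moves according to \eqref{motion}, with $U$ replaced by
\begin{equation}\label{drive}
U-TU+q\,r_jg_n^j(t)\,z^{q-1}.
\end{equation}

\begin{proposition}\label{control}
If $n_0$, and then $j_0$, are large enough, the cores can be chosen so that for all $n\ge n_0$ model $n$ has a solution on $\cL_n$, and on this set
\begin{equation}\label{residual}
\max_{l\le b_0}\big|c_l-q\,r_{j_0}g_n^{j_0}\,\mathbf 1_{l=q-1}\big|+\max_g\big(D_n^4|\cW'(Z_g(t))|+D_n^5|\cW''(Z_g(t))|\big)\le\eps_n .
\end{equation}
\end{proposition}

Only the first term is used later. The second one keeps the surroundings of $Z_g(t)$ calm enough for the next generation.

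\subsection{Proof of Proposition \ref{control}}
Constants in this proof do not depend on $n$, $n_0$ or $j_0$.

\medskip
\emph{a) Existence and stability.} We write the particles of packet $j$ as $z_j(w+\Xi_j(t,w))$, $w\in\mathbb D_{\sigma_j}$, with $\Xi=(\Xi_j)$ in a small ball of $\ell^\infty(C^{1,1/2})$. The field $U_i$ is $O(N_i^{-1/3}z_i^b)$, and its $l$-th Taylor coefficient is $O(N_i^{-1/3}z_i^{b-l})$. Since $b_0\le b<b_0+1$, we have near packet $j$
\begin{equation}\label{taylor}
|U_i-TU_i|\lesssim N_i^{-1/3}z_j^b\quad\text{for all }i,\qquad|U_\ext-TU_\ext|\lesssim z_j^{b_0+1}.
\end{equation}
These bounds also hold in the scaled $C^{1,1/2}$ norm, by Cauchy's estimates and, for $i=j$, by Lemma \ref{cauchy2}. As $r_jz_j^{q-1}\asymp z_j^b$, the equation for $\Xi$ has a bounded holomorphic right-hand side. The contribution of the packets to the $c_l$, and to $\cW$ near the $Z_g$, is holomorphic in $\Xi$ and tends to $0$ as $j_0\to\infty$.

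A block of generation $n'$ has total variation $O(R_{n'}^2)$. At distance at least $D_{n'}^2/4$ from its center, its field and the first three derivatives are $O(R_{n'}^2D_{n'}^{-8})$. It moves its own center with velocity $O(R_{n'})$. Hence, on $\cL_n$, the differences between any two of the centers and points $Z_g(t)$ change by a factor $1+o(1)$ as $n_0\to\infty$, and every block feels an external field with derivative at most $1$. By Subsection \ref{blocks}, models $n$ and $n+1$ have solutions on $\cL_n$, whatever the cores are.

Let $X$ be the unknowns of model $n$. We use the maximum norm $\|\cdot\|_n$, with weight $1$ for $\Xi$, weight $D_{n'}^4$ for the centers and shapes of generation $n'$, and weight $D_n^4$ for the $Z_g(t)$. By the above bounds, the equation for $X$ is $O(\nu_n)$-Lipschitz in this norm. The quantities in \eqref{residual}, with their starred copies, form the \emph{residual}, which is $O(1)$-Lipschitz. So a forcing of size $\eps$ on $\cL_n$, or on $\cL(\nu_n,M)$, changes $X$ and the residual by $O(\eps)$ there.

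Model $n_0$ has no blocks, and \eqref{residual} holds for it if $j_0$ is large. Assume that \eqref{residual} holds at rank $n$, and call $X^0$ the solution of model $n$. We drop the index of $D$, $R$, $h$.

\medskip
\emph{b) An ideal correction.} Let $Z_{g,i}(t)$ be the trajectory of $Z_g+D\mathsf u_i$ in the flow $X^0$. We add at this point the vorticity $\frac12Q_{g,i}(t)\pa_1^2\delta_{Z_{g,i}(t)}$, with $Q_{g,i}=Q_{g,i}^*$. Its field is $Q_{g,i}/(2\pi i(Z-Z_{g,i})^3)$, plus a regular part. This forces $X$ by $O(|Q|)$ in $\|\cdot\|_n$, and adds a term $\mathcal D(t,X)Q$ to the residual. As long as $\|X-X^0\|_n\le\eps_n^{1/2}$, the matrix $\mathcal D$ is close to a fixed one, which is invertible by \eqref{sites} and \eqref{five}. We define $Q$ as a function of $(t,X)$ by requiring that the total residual vanish. Then $|Q|\lesssim\eps_n+\|X-X^0\|_n$. By Gronwall's lemma the resulting system has a solution $X^1$ on $\cL_n$, with $|Q|\lesssim\eps_n$.

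\medskip
\emph{c) Realization by blocks.} We take the cores of generation $n$ from Lemma \ref{quad}, with $F=Q_{g,i}/\eps_n$. Let $X^2$ be the old unknowns in model $n+1$. Bounding the new blocks by their total variation, we get $\|X^2-X^0\|_n\lesssim R^2$. So the new centers stay within $O(D^2)$ of the $Z_{g,i}(t)$. Moreover, by \eqref{residual} and the bound on third derivatives, the external field of a new block has first and second derivatives $O(D)$. This has two consequences.

First, the shape of the block is within $O(D)$ of its shape in the free plane. Second, let $P=\int(Z-Z_c)\,\omega$ be its dipole moment, which vanishes at $t=0$. The self-interaction does not contribute to $\dot P$, and the total circulation is zero. A Taylor expansion of the external field gives $|\dot P^*|\lesssim D|P|+DR^4$, hence $|P|\lesssim DR^4$.

Thus, on $\cL(\nu_n,M)$, the quadrupole moments of a block and its twin add up to $Q_{g,i}+O(\eps_nh^{1/2}+DR^4)$. At distance $r\gtrsim D$, the field of the pair differs from the ideal one by
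\[
O\big((\eps_nh^{1/2}+DR^4)r^{-3}+DR^4r^{-2}+(D^2R^4+R^5)r^{-4}\big)=O(\eps_nh^{1/2}r^{-3}),
\]
because $DR^4=\eps_nh^2$. The regular parts differ by $O(\eps_nh^{1/2})$. With \eqref{gn}, we obtain $\|X^2-X^1\|_n\lesssim\eps_nh^{1/2}$. Since $D_{n+1}\le D_n$, the residual of model $n+1$ is $O(\eps_nh^{1/2})$, hence at most $\eps_{n+1}$, on $\cL(\nu_n,M)\supset\cL_{n+1}$. \qed

\section{Proof of Theorem \ref{thm1}}\label{sec4}

Let $\omega^0$ be the sum of all packets $j\ge j_0$ and of all blocks of Proposition \ref{control}, and let $u^0$ be its velocity. The supports are disjoint, so $|\omega^0|\le3$. This datum does not depend on $\varphi$. We work on $[0,T]$, where $T=t_{k_0}$ and $k_0$ is so large that $s_{k_0}^{1-3\delta}\le r_{j_0}$ and that the blocks stay in their disks.

\subsection{Approximate solutions}
Fix $\varphi$ and a large integer $J$. We start from all the blocks and the packets $j\le J$. To keep particles away from the vertex, we transport the vorticity by $\nabla^\perp(\chi^J\psi)$. Here $\psi$ is the stream function that vanishes on the sides of the corner, and the cutoff $\chi^J$ is $0$ near the vertex and $1$ outside $\{|\zeta|\le y_J^2\}$. This velocity is divergence free, tangent to the sides, and log-Lipschitz in the half-disk and the disks of Subsection \ref{charts}. So the usual construction \cite[Chapter 2]{MP} gives a solution with an area preserving flow, as long as the vorticity stays in these sets. All our estimates of trajectories take place where $\chi^J=1$.

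The labels are defined with the function
\[
s=s_*\quad\text{if }a\le\tfrac12,\qquad\qquad\dot s=W(t,x_0(s)),\ \ s(0)=0\quad\text{if }a>\tfrac12 .
\]
In the second case $q=1$, the field $W$ is continuous, and we take any solution of the ODE. As before, $V=W-\dot s$.

The parameter $\varphi$ enters only once: \emph{at time $t_{J+1}$, we replace the measure $\mu_J$ by its image under $S_J^\varphi$.} This changes the maximum of its vorticity by a factor at most $2$.

Let $\bar k$ be the first index with $s_{\bar k}\le r_J$. We redefine $I_{\bar k}=[0,t_{\bar k}]$, so that the intervals $I_k$, $k_0\le k\le\bar k$, cover $[0,T]$.

\subsection{Comparison with the model}
Let $\lambda\in(r_J,r_{j_0}^{1/2})$ be of the form $\sqrt{r_ir_{i+1}}$, $i\in\mathbb Z$. We call packet $j$ \emph{large} if $r_j>\lambda$, and \emph{small} otherwise. Let $U^>$ be the sum of $U_\ext$ and of the fields of the large packets, and $W^>$ the corresponding field in the variable $\zeta$. In the next lemma, $N=\lambda^{-\beta}$ and $\lap$ refers to $G=\lambda^{-\delta}$.

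\begin{lemma}\label{compare}
Let $t\le t_k\le T$, with $s_k^{1-3\delta}\le\lambda$. Assume that on $[0,t]$ the small packets lie in $\{|\zeta|^a\le\lambda/2\}$, and that their total field has speed at most $\cE\le N^{-1/2}\lambda^{1/a}$ on $\{|\zeta|^a=\lambda\}$. Then the speed of $W^>-\dot s_*$ in $\{|\zeta|^a\le\lambda\}$ is $\lap\cE+N^{-3.5}\lambda^{1/a}$.
\end{lemma}
\begin{proof}
Let $\varrho=\lambda^{1/(aq)}$ and $E=(\cE\lambda^{-1/a}+N^{-3.5})\varrho^b$. Note that $\varrho^b\ge\lambda^{2/a}$. We must show that $|U^>-q\dot s_*z^{q-1}|\lap E$ for $|z|\le\varrho$. Let $n$ be the first index with $\eps_n\le\lambda^{20/a}$. As $t\le|\log\lambda|^{-1/2}$, our choice of $M$ gives $[0,t]\subset\cL_n$. We mark the quantities of model $n$ with a hat.

\emph{a) Study of the model.} We apply Lemma \ref{packet} to each packet of the model, with labels defined by $s=\int_0^tr_jg_n^j$. Here $A_j\asymp1$. When $|z|/z_i$ is small or large, we have
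\begin{equation}\label{taylor2}
|\hat U_i|\lesssim\hat m_iz_i^b,\qquad|\hat U_i-T\hat U_i|\lesssim\hat m_i|z|^b\min\big(1,(|z|/z_i)^{b_0+1-b}\big).
\end{equation}
Suppose that $\hat m_i\lap N_i^{-p}$ for all $i$, with $1\le p\le4$. As $\beta$ is small, \eqref{taylor} and \eqref{taylor2} give $[\hat V-\hat W_j]_j\lap N_j^{-p}$, where $\hat V$ corresponds to $\hat U-T\hat U$. The case $p=1$ only uses the total variation of the packets. It yields $\hat e_j\lap N_j^{-1}$. By i) and ii), we may then take $p=2$, and $[\hat W_j]_j\lap N_j^{-2}$. By iv), we get $\hat m_j\lap N_j^{-4}$.

We insert this bound in \eqref{taylor2}, and use \eqref{cut}, \eqref{gn} and \eqref{residual}. We obtain
\begin{equation}\label{modelok}
|\hat U^>-q\dot s_*z^{q-1}|\lesssim E\qquad\text{for }|z|\le\varrho .
\end{equation}
We also obtain that, near a large packet, its driving field \eqref{drive} equals $\hat U^>+O(E)$.

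\emph{b) Stability.} Let $\Delta$ be the supremum of $|Z-\hat Z|$ over the particles of the blocks of generation less than $n$, and of $z_j^{b-1}|z-\hat z|$ over the particles of the large packets $j$. We argue as long as $\Delta\le N^{-1/4}\varrho^b$. By the maximum principle, the true small packets contribute $O(E)$ to $U$ in $\{|z|\ge\varrho\}$. In both systems the small packets have total variation $O(\varrho^{b+1})$, so they contribute $O(E)$ to $U_\ext$ and to the velocity of the blocks. The generations $n'\ge n$ occupy an area $O(R_n^2)$, and create velocities $O(R_n)=O(E)$.

By Lemma \ref{cauchy1}, it follows that $|U^>-\hat U^>|\lesssim E+\Delta|\log\Delta|$, and the same bound holds for $\cW-\hat\cW$ near the blocks. The model velocities are uniformly log-Lipschitz near the blocks. By \eqref{taylor}, they are uniformly Lipschitz in $z$ near each packet. Therefore $\dot\Delta\lesssim E+\Delta|\log\Delta|$, and $\Delta\lesssim E^{1-CT}$. For $T$ small this is $\lap E$. The restriction on $\Delta$ is thus never reached, and \eqref{modelok} gives the result.
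\end{proof}

\subsection{Uniform estimates}
Let $t\in I_k$, and set $\bar A_j=(1+s_k/r_j)^{(1-a)/a}$. Let $k_*$ be the first index with $(s_k/r_{k_*})^{(1-a)/a}\ge N_k^{1.01}$. The difference $k_*-k$ does not depend on $k$, and $\bar A_{k_*}\approx N_k^{1.01}$. The packets $j>k_*$ form the \emph{wake}. We do not follow their motion, and only show that they stay in a thin strip. For the other packets, $e_jr_j$ is the maximal displacement of the labels.

\begin{proposition}\label{uniform}
The approximate solution exists on $[0,T]$, and for $t\in I_k$:
\begin{itemize}
\item[(a)] $|s-s_*|\le N_k^{-1/2}s_k$;
\item[(b)] $e_j\le N_j^{-0.9}$ and $m_j\le\bar A_j^2N_j^{-3.5}$ for $j\le k_*$;
\item[(c)] the wake lies in $\{|y|\le y_{k_*},\ |\zeta|^a\le s_k^{1-\delta}\}$.
\end{itemize}
Moreover, for $j\le k_*$ we have $e_j\lap N_j^{-1}$ and
\begin{equation}\label{noise}
\Big[V-\sum_{|i-j|\le1,\ i\le k_*}W_i\Big]_j\lap\mathfrak n_j:=\bar A_j^2N_j^{-3.5}+N_j^{-1.9}+\bar A_jN_j^{-2.01}.
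\end{equation}
\end{proposition}
\begin{proof}
We use a continuity argument on each $I_k$, for decreasing $k$. The bounds on the earlier intervals imply (a), (b), (c) for the index $k$, with strict inequalities, up to the beginning of $I_k$. We assume (a), (b), (c) on $[0,t]$ and improve them. Note that $A_j\lesssim\bar A_j$, and that $m_i\lap N_i^{-1.9}$ for $i\le k_*$.

\medskip
\emph{Proof of \eqref{noise}.} Let $\lambda$ be the smallest number $\sqrt{r_ir_{i+1}}$ above $\max(r_j,s_k)^{1-3\delta}$. Then $\lambda\approx r_j+s_k$. By Lemma \ref{strip}, the speed of the wake's field is $\lap N_k^{-1}y_{k_*}$. This is $\lap\mathfrak n_jy_j$, because
\begin{equation}\label{wake}
(y_{k_*}/y_j)^{1-a}\lesssim\bar A_j/\bar A_{k_*}.
\end{equation}
By Lemma \ref{packet} iii), a small packet $i\le k_*$ creates a speed $\lap m_iy_i$ on $\{|\zeta|^a=\lambda\}$, and also on $\cQ_j$ if $|i-j|\ge2$. The sum of these bounds over $i\ge j-1$ is $\lap N^{-1.9}y_j$. For the small packets $i\le j-2$ we use (b) and
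\[
\bar A_i^2y_i\asymp(r_i+s_k)^{2(1-a)/a}\,y_i^{2a-1}.
\]

If $a\le1/2$, this quantity is $\lap\bar A_j^2y_j$, and so is $\lambda^{1/a}$. Lemma \ref{compare} applies with $\cE\lap\mathfrak n_jy_j$, and \eqref{noise} follows.

If $a>1/2$, this quantity is $\lap\lambda^{1/a}$, and Lemma \ref{compare} applies with $\cE\approx N^{-3.5}\lambda^{1/a}+\mathfrak n_jy_j$. Now $V=W-W(x_0)$, and we estimate the contributions to $[V]_j$ one by one. By Cauchy's estimate, that of $W^>$ is $\lap A_j\cE\lambda^{-1/a}\lap\mathfrak n_j$. By the last bound in iii), that of a small packet $i\le j-2$ is
\[
\lap m_iA_j/A_i\lesssim m_i\bar A_j/\bar A_i\lap\mathfrak n_j .
\]
The values $W_i(x_0)$, $j-1\le i\le k_*$, contribute $\lap N^{-1.9}$, by iii). By Lemma \ref{strip}, the value at $x_0$ of the wake's field contributes $\lap N_k^{-1}(y_{k_*}/y_j)^a$. This is $\lap\mathfrak n_j$ by \eqref{wake}, as $a>1-a$. So \eqref{noise} holds in both cases.

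\medskip
\emph{Improvement of (b).} We have $\bar A_j\lap N^{1.01}$, hence $\mathfrak n_j\lap\min(N^{-1},\bar A_jN^{-1.9})$. By Lemma \ref{packet} i) and \eqref{noise}, the same bound holds for $[W_j]_j$ and $[V]_j$. Thus $e_j\lap N^{-1}$, by \eqref{rates}. The shear applied to packet $J$ respects this bound. If $j\le k-2$, iv) gives $m_j\lap\bar A_j^2N^{-3.8}$. If $j\ge k-1$, then $\bar A_j\gtrapprox N$, and ii) gives the same.

\medskip
\emph{Improvement of (a) and (c).} We take $j=\min(k_*,J)$ above, so that $\lambda\approx s_k$. By Lemmas \ref{strip} and \ref{compare}, $|W-\dot s_*|\lap N^{-1}s_k$ where $|\zeta|^a\asymp s_k^{1-\delta}$, and also at $x_0$ if $q=1$. This improves (a). It also improves the second bound in (c), since $|\frac d{dt}|\zeta|^a|\le|W|$.

It remains to bound $\dot y$ in the set of (c). The wake, packet $k_*$ and $W^>$ contribute $\lap N^{-1}y_{k_*}$. For $W^>$ in the case $a>1/2$, we use here that $\Im W^>$ vanishes on the real axis. Let $i<k_*$ be a small packet.
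\begin{itemize}
\item If $a>1/2$, then $W_i$ is holomorphic for $|y|<y_i/2$ and real on the axis. By Lemma \ref{strip} and Cauchy's estimate, it contributes $\lap N^{-1}y_{k_*}$.
\item If $a\le1/2$, we have seen that $y_i\lap N^{2.02}\bar A_i^{-2}y_{k_*}$. When $\bar A_i\ge N^{0.2}$, i) gives a speed $\lap\bar A_iN^{-1.9}y_i\lap N^{-0.08}y_{k_*}$. Otherwise iii), with $\gamma\asymp1/A_i$, gives a speed $\lap\bar A_i^5m_iy_i\lap N^{-0.48}y_{k_*}$.
\end{itemize}
So $|\dot y|\le y_{k_*}/4$. At the beginning of $I_k$ the wake lies in $\{|y|\le2y_{k_*+1}\}$, and (c) is improved.
\end{proof}

\subsection{Transmission of the phase}
We now describe the packets within a fraction of their wavelength. For $k\ge j+2$, let $d_j^k$ be the largest change of $(\xi_j,\xi_{j+1})$ between times $0$ and $t_k$, over the particles of packet $j$. Let $d_j^{j+1}$ be the largest distance, in the same coordinates, between the position at time $t_{j+1}$ and the image of the initial position under $S_j^\varphi$. We set $d_j^k=0$ if packet $j$ is absent or if $k>\bar k$.

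\begin{proposition}\label{phase}
For $k_0\le j\le J$, we have $d_j^{j+1}\le G_j^{-1/2}$.
\end{proposition}
\begin{proof}
Let $\eta=(1-a)/300$, $c=(1-a)/a$, and $t\in I_k$ with $k\ge j$. Then $\mathfrak n_j\lap N^{-1-3\eta}$.

\medskip
\emph{a) The label $p^{\sigma_k}$ is frozen during $I_k$.} Call $t$ \emph{quiet} if $A_j\le N_j^{1-3\eta}$, and \emph{loud} otherwise. All times in $I_{\bar k}$ are quiet. At quiet times, Lemma \ref{packet} i), the bound $e_i\lap N^{-1}$ and \eqref{noise} give $[V]_j\lap N^{-1-3\eta}$. So both phases vary at a rate $\lap N^{-3\eta}$. At loud times $|s|\ge s_jN_j^{-1/4}$. By (a), $s=s_*(1+O(N^{-1/4}))$, and $p^{\sigma_k}$ is the active label. By \eqref{rates}, its phase varies at a rate $\lap1/A_j$. Altogether, this phase changes by at most $N^{-2\eta}$ during $I_k$.

From now on $k\ge j+1$, and we study the passive phase at loud times. Rates that are $\lap N^{-2\eta}$ will be called negligible. By \eqref{noise}, only the packets $j-1$, $j$ and $j+1$ matter. Since $A_j\lesssim N_jG_j^{-c(k-j)}$, Lemma \ref{packet} i) shows that packets $j-1$ and $j$ contribute at most
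\begin{equation}\label{self}
G_j^{C-c(k-j)}\big(d_j^{k+1}+d_{j-1}^{k+1}\big)
\end{equation}
to the rate, up to a negligible term. Packet $j+1$ is negligible unless it is aligned with packet $j$, by ii) and iii).

\medskip
\emph{b) The aligned packet $j+1$.} Assume that $\sigma=\sigma_k=\sigma_{j+1}$, so that the passive phase is $\xi_j$. By \eqref{labels}, the contribution of packet $j+1$ to $\dot\xi_j$ is $-\ell_j^{-1}E^{-\sigma}\Im W_{j+1}$, up to a negligible term. Let $\zeta\in\cQ_j$, $\zeta'\in\cQ_{j+1}$ and $v=x-x'$. At loud times $|v|+y_j\lesssim N^{-a/2}|x_0|$. By \eqref{BS},
\[
\Im K(\zeta,\zeta')=\mathcal P(v,y,y')+O(|x_0|^{-1}),\qquad\mathcal P=-\frac1{2\pi}\Big(\frac v{v^2+(y-y')^2}-\frac{\iota_{j+1}v}{v^2+(y+y')^2}\Big),
\]
and the gradient of the remainder is $O(|x_0|^{-2})$. Thus $|\pa_{x'}^m\Im K|\lesssim\vartheta_{j+1}(|v|+y_j)^{-1-m}$ for $m=0,1$, and $|\pa_{y'}K|\lesssim(|v|+y_j)^{-2}$. Let $\Lambda=\Lambda_{j+1}(s)$. By \eqref{labels} and \eqref{active},
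\begin{equation}\label{linear}
\begin{gathered}
v=\sigma\Lambda(\xi_{j+1}-\xi_{j+1}')+O\big(N^{-a/2}(|v|+y_j)\big),\\
E^{-\sigma}=2\kappa a(|x_0|/y_j)^{1-a}\big(1+O(G_j^{-1})\big).
\end{gathered}
\end{equation}
The mass of $|f_{j+1}|$ per unit of $\Lambda\xi'_{j+1}$, multiplied by $E^{-\sigma}/\ell_j$, is $O(B_{j+1})$. Recall also that $B_{j+1}\vartheta_{j+1}\lesssim L_j^2$.

Let us move each particle of packet $j+1$ to its reference position. This is its initial label if $k>j+1$, and the image of that label under $S_{j+1}^\varphi$ if $k=j+1$. By a), its active phase changes by at most $d_{j+1}^{k+1}+N^{-2\eta}$. In the inductions below this number is at most $2G_j^{-1/2}$, so $x'$ changes by less than $y_j$. The change of the passive label, which is $\lap r_j/N$, has a negligible effect. Up to a negligible term, we have therefore changed $\dot\xi_j$ by at most
\begin{equation}\label{forward}
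CL_j^2\,(\Lambda/y_j)\,d_{j+1}^{k+1}\le L_j^C\,G_j^{-c(k-j-1)}\,d_{j+1}^{k+1}.
\end{equation}
It is essential that this bound loses only a power of $L_j$, and no power of $G_j$.

\medskip
\emph{c) Before the wave arrives.} If $k>j+1$, the reference packet is the undisplaced one, and its field is negligible by Lemma \ref{packet} i). We integrate \eqref{self} and \eqref{forward} from time $0$. For $k\ge j+2$, this gives
\[
d_j^k\le N_j^{-\eta}+\sum_{k'\ge k}\Big(L_j^CG_j^{-c(k'-j-1)}d_{j+1}^{k'+1}+G_j^{C-c(k'-j)}\big(d_j^{k'+1}+d_{j-1}^{k'+1}\big)\Big).
\]
Let $l_0$ be an integer with $cl_0\ge C+2$. We claim that
\[
d_j^k\le2N_j^{-\eta}\,G_j^{(C+2)(l_0-(k-j))_+}\qquad(k\ge j+2).
\]
This follows by induction on decreasing $k$. Indeed $N_{j-1}^{-\eta}\le G_jN_j^{-\eta}$, so the first part of the sum is $O(L_j^CG_j^{-c})$ times the claimed bound, and the second part is $O(G_j^{-1})$ times it. Thus $d_j^k\lap N_j^{-\eta}$ for $k\ge j+2$. For $j=J$ there is no packet $j+1$, so this bound persists until time $t_{J+1}$, when $S_J^\varphi$ is applied. Hence $d_J^{J+1}\lap N_J^{-\eta}$.

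\medskip
\emph{d) The wave.} Let $k=j+1\le J$. We compute the field of the sheared reference packet. We replace $(y,y')$ by $(y_j,y_{j+1})$, and keep only the main terms in $\Im K$ and in \eqref{linear}. This changes the kernel by $O(G_j^{-1}\vartheta_{j+1}(|v|+y_j)^{-1})$, hence $\dot\xi_j$ by $O(L_j^CG_j^{-1})$. The kernel now depends only on the active phases, and we can use \eqref{echo} with index $j+1$.

On packet $j$ we have $|\xi_{j+1}|\le n_{j+1}+1$. So an integration by parts removes the cutoff $\chi$ from \eqref{echo}, with a negligible error. Since $\mathcal P$ is odd in $v$, and
\[
\int_\R\mathcal P(v,y_j,y_{j+1})\sin(v/\Lambda)\,dv=-\Theta_{j+1}(\Lambda),
\]
the definition of $\alpha_{j+1}$ shows that the contribution to $\dot\xi_j$ is
\[
B_{j+1}\Theta_{j+1}(\Lambda)\sin(\xi_{j+1}-\varphi)+O(L_j^CG_j^{-1}).
\]
With the same error, we may replace $s$ by $s_*$ in $\Lambda$, and $\xi_{j+1}$ by its initial value. At quiet times $B_{j+1}\Theta_{j+1}(\Lambda_{j+1}(s_*))$ is negligible. By \eqref{Bj}, the integral of the main term over $I_{j+1}$ is therefore $\sin(\xi_{j+1}(0)-\varphi)$. Adding \eqref{self} and \eqref{forward}, and using c), we get
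\[
d_j^{j+1}\le L_j^C\big(d_{j+1}^{j+2}+G_j^{-1}\big).
\]
As $G_{j+1}/G_j=e^{\delta^2L_j}$ exceeds any power of $L_j$, the proposition follows by induction on decreasing $j$.
\end{proof}

\subsection{Conclusion of the proof}
Fix $\varphi$ and let $J\to\infty$. The vorticities $\omega^J$ are uniformly bounded, and supported in a fixed bounded set. Their values at $t=0$ converge to $\omega^0$ in $L^1$, and their jumps at time $t_{J+1}$ tend to $0$ in $L^1$. The cutoff $\chi^J$ equals $1$ on any given compact subset of $\Omega$, for $J$ large. Along a subsequence, $\omega^J(t)$ therefore converges weakly-$*$ in $L^\infty$, uniformly in $t\in[0,T]$, and the velocities converge locally uniformly.

The limit $\omega^\varphi$ solves the vorticity equation with datum $\omega^0$. This holds for all test functions whose gradient has compact support in $\Omega$. Its velocity $u^\varphi$ is given by the Biot-Savart law with zero circulations. Hence $u^\varphi$ is tangent to the boundary and satisfies \eqref{weak} on $[0,T)$. We extend it to all times by \cite[Theorems 1 and 2]{GVL}. These provide a global Yudovich solution for any such datum with bounded vorticity of bounded support.

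Up to time $t_{j+1}$, the trajectories of packet $j$ stay in a compact subset of $\Omega$, where all velocities are uniformly log-Lipschitz. So they converge to the trajectories of $u^\varphi$, which are uniquely determined by $u^\varphi$. Since $2\kappa y^a=p^++p^-$ and $\ell_{j+1}\le\ell_j$, Proposition \ref{phase} gives, for each particle of packet $j\ge k_0$,
\[
2\kappa\big(y(t_{j+1})^a-y(0)^a\big)=\ell_j\Big(\sin\big(\xi_{j+1}(0)-\varphi\big)+O(G_j^{-1/2})\Big).
\]
The values of $\xi_{j+1}(0)$ cover a full period. If $u^\varphi=u^{\varphi'}$ on some interval $(0,t)$, we let $j\to\infty$ and obtain $\varphi=\varphi'$. This proves Theorem \ref{thm1}, and Theorem \ref{thm2} follows. \qed

\section{Final remarks}

\emph{The two excluded cases.} The gain at each passage is $A_j\asymp(|s|/r_j)^{(1-a)/a}$. At a flat point one would have $a=1$, and there is no gain. If $\theta\le\pi/2$, the potential flow takes an infinite time to bring a boundary particle to the vertex, and there is no passage. In both cases uniqueness holds when the rest of the boundary is smooth \cite{Yud,LMW}.

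\medskip
\emph{The initial data.} Our $\omega^0$ changes sign, and its support reaches the corner, so there is no conflict with \cite{Lac,LZ,HZ,AN1}. It is smooth in $\Omega$ except at the points $Z_g$, where it is discontinuous. The proof uses these discontinuities to break analyticity in time. It does not decide whether one corner suffices for non-uniqueness with H\"older continuous vorticity, and it does not treat corners with curved sides.

\appendix
\section{Cauchy integrals}\label{app}

\begin{lemma}\label{cauchy1}
Let $\mu$ be a signed measure on $\C$ whose support has diameter at most $H$. Let $\tilde\mu$ be its image under an injective map that moves points by at most $\Delta$. If both measures have densities bounded by $\varpi$, then for all $z$
\[
\Big|\int\frac{d\mu(z')}{z-z'}-\int\frac{d\tilde\mu(z')}{z-z'}\Big|\lesssim\varpi\Delta\log(2+H/\Delta).
\]
\end{lemma}
\begin{proof}
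The particles with $|z-z'|\le2\Delta$ contribute $O(\varpi\Delta)$ to each integral. For the others, the kernel changes by at most $2\Delta|z-z'|^{-2}$.
\end{proof}

\begin{lemma}\label{cauchy2}
Let $\mathcal A$ be a closed disk or annulus, $f\in C^{1/2}$ a function supported in its interior, and $\mathsf M$ an invertible $\R$-linear map of $\C$. On a small ball around $\mathsf M$ in $C^{1,1/2}(\mathcal A;\C)$, the map
\[
Y\mapsto\mathcal C_f[Y]=\frac1{2\pi i}\int\frac{f(w')\,dw'}{Y(\cdot)-Y(w')}\in C^{1,1/2}(\mathcal A;\C)
\]
is holomorphic and bounded by $C\|f\|_{C^{1/2}}$. The radius and the constant are uniform for $\mathsf M$ in a compact set of invertible maps.
\end{lemma}
\begin{proof}
Such a $Y$ is bi-Lipschitz. The function $\mathcal C_f[Y]\circ Y^{-1}$ is the Cauchy integral of $(f/|\det\nabla Y|)\circ Y^{-1}\in C_c^{1/2}(\C)$, so the bound is Schauder's estimate. By dominated convergence, the value of $\mathcal C_f[Y]$ at each point is holomorphic in $Y$. Together with the bound, this implies holomorphy with values in $C^{1,1/2}$.
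\end{proof}

\end{document}
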